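\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ub}{\underline\beta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The Threshold and Critical Exponent of Maximum Likelihood for Sign, Phase and Quaternion Synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak recovery threshold and the critical exponent of the maximum likelihood estimator for Gaussian synchronization over $\Z_2$, $U(1)$ and $SU(2)$. In each case the estimator correlates with the signal if and only if the signal-to-noise ratio $\lambda$ exceeds the spectral threshold $1$. Its overlap near the threshold is of order $(\lambda-1)^{3/4}$, which is much smaller than the overlap of the top eigenvector. The exponent comes from a proof of the $h^{7/3}$ law of Parisi and Toulouse for the magnetization of a spin glass in a weak field, uniformly down to zero temperature. The main step is to show that the Parisi measures of the $U(1)$ and $SU(2)$ spin glasses have an interval in their support throughout the low temperature phase. The results extend to non-Gaussian data, including minimum bisection in block models of large degree.
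\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be the real numbers, the complex numbers or the quaternions, and let $r\in\{1,2,4\}$ be its real dimension. Its unit sphere $S$ is the group $\Z_2$, $U(1)$ or $SU(2)$. Suppose that an unknown vector $x^0\in S^N$ is observed through the noisy relative measurements
\begin{equation}\label{eq:model}
Y_{ij}=\frac{\lambda}{N}\,x^0_i\,\overline{x^0_j}+W_{ij},\qquad i<j,
\end{equation}
where $\lambda>0$ and the $W_{ij}$ are independent centred Gaussian vectors in $\F\cong\R^r$ with covariance $I/(rN)$. The task is to estimate $x^0$ up to a global group element.

Synchronization is a basic model for clock alignment, orientation estimation and community detection \cite{Singer,JMR}. In the real and complex cases, much is known about it. The top eigenvector of the data has limiting overlap $\sqrt{1-\lambda^{-2}}$ with the signal for $\lambda>1$ \cite{BGN}, and the signal cannot be reliably detected for $\lambda<1$ \cite{PWBM}. For $\Z_2$, the Bayes risk was computed in \cite{DAM}, and the semidefinite relaxation also has its threshold at $1$ \cite{MS}. For $U(1)$, the maximum likelihood estimator (MLE) is well understood when $\lambda\to\infty$ \cite{BBS,GZ}.

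It is natural to ask where the MLE itself starts to work, and how well. Javanmard, Montanari and Ricci-Tersenghi \cite{JMR} studied this question for $\Z_2$ and $U(1)$ by non-rigorous methods. The replica symmetric approximation places the threshold at $\sqrt{\pi/2}$ and $2/\sqrt\pi$ respectively, but replica symmetry is broken there. For $\Z_2$ the value predicted in \cite{JMR} is $1$. This is the zero temperature case of Toulouse's prediction \cite{Toulouse} that the ferromagnetic phase of the Sherrington--Kirkpatrick (SK) model has a vertical boundary. Parisi and Toulouse \cite{Parisi,PT} further predicted that the magnetization of the SK model in a weak field $h$ is $h-\Theta(h^{7/3})$.

For Ising spins there has been rapid progress. Following \cite{AC15,ACZ,Zhou}, Lopatto \cite{Lopatto} proved that the zero-field Parisi measure of the SK model is supported on an interval. Its zero temperature analogue is in \cite{Chen26,OAI}, and external fields are studied in \cite{Lopatto2}. The closest work to ours is that of Pei \cite{Pei} on the vertical boundary of the SK model, and we do not claim the location of the Ising boundary as new. To our knowledge, the threshold for $U(1)$ and $SU(2)$ was open, as was the critical exponent for each of the three groups.

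We settle these questions here. In all three cases the threshold is $1$, and the overlap is of order $(\lambda-1)^{3/4}$. Thus maximum likelihood starts to work exactly when the spectral method does, but just above that point its overlap is smaller by an unbounded factor. See Section~\ref{sec:main}. These conclusions depend only on the first two moments of the data. See Sections~\ref{sec:univ} and~\ref{sec:examples}.

Let us describe the tools. Our starting point is the pseudo-likelihood theory of Grant, Jagannath and Ko \cite{GJK}. They treat an optimization based estimator as the zero temperature limit of a mismatched posterior, replace the data by a Gaussian spin glass, and read the overlap off a Parisi-type variational problem. We carry this out for group-valued parameters and then solve the variational problem near the threshold, a question not taken up in \cite{GJK}.

The answer depends on whether the Parisi measure has a gap immediately above its smallest point. The plan of ruling out such a gap by comparing the optimality conditions at its two ends is used for Ising spins in \cite{Lopatto,Pei}. Our main new ingredient is an inequality for radial perturbations of the Gaussian measure, Proposition~\ref{prop:key}, which rules out the gap in every dimension $r\ge2$. For $r=1$ we quote the zero-field results of \cite{Lopatto,Chen26} at this one step. The exponents then follow from a Hermite expansion.

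\section{The Threshold and the Critical Exponent}\label{sec:main}

\subsection{Data model and notation}
We identify $\F$ with $\R^r$, so that $1=e_1$ and $a\cdot b=\operatorname{Re}(a\bar b)$. The signal $x^0\in S^N$ is arbitrary. An MLE for \eqref{eq:model} is any maximizer $\hat x$ over $S^N$ of
\begin{equation}\label{eq:lik}
L_N(x)=\sum_{i<j}Y_{ij}\cdot(x_i\overline{x_j}).
\end{equation}
Its quality is measured by the overlap, or cosine similarity,
\[
M_N(x)=\Big|\frac1N\sum_{i}\overline{x^0_i}\,x_i\Big|\in[0,1].
\]
Norms of derivative tensors are Hilbert--Schmidt norms. We write $a\asymp b$ if $cb\le a\le Cb$. The positive constants $c,C$ depend only on $r$ and, where it appears, on the parameter $\ub$ below.

\subsection{Performance of the maximum likelihood estimator}
Our main result is the following.

\begin{theo}\label{thm:mle}
Let $r\in\{1,2,4\}$. There is a convex function $\cL$ on $(0,\infty)$ such that $N^{-1}\max L_N\to\cL(\lambda)$ almost surely. Put $M_\pm(\lambda)=\sqrt{2\cL'(\lambda\pm)}$. Almost surely, for every sequence of MLEs, all limit points of $M_N(\hat x)$ lie in $[M_-(\lambda),M_+(\lambda)]$. Moreover:
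\begin{enumerate}
\item If $\lambda\le1$, then $M_+(\lambda)=0$.
\item If $\lambda>1$, then $M_-(\lambda)>0$.
\item For $1<\lambda\le2$,
\[
M_\pm(\lambda)\asymp(\lambda-1)^{3/4}\qquad\text{and}\qquad \cL(\lambda)-\cL(1)\asymp(\lambda-1)^{5/2}.
\]
\end{enumerate}
\end{theo}

By convexity, $M_-=M_+$ outside a countable set of $\lambda$, and then the overlap converges. For comparison, the spectral overlap $\sqrt{1-\lambda^{-2}}$ is of order $(\lambda-1)^{1/2}$.

\subsection{The null model in a weak field}
Theorem~\ref{thm:mle} will follow from a statement about pure noise. Let $H_N(\sigma)=\sum_{i<j}W_{ij}\cdot(\sigma_i\overline{\sigma_j})$. This is the SK Hamiltonian for $r=1$ and the mean-field gauge glass for $r=2$. With $d\sigma$ the uniform probability measure, set
\[
F_{N,\beta}(h)=\frac1{\beta N}\log\int_{S^N}\exp\Big(\beta H_N(\sigma)+\beta h\sum_i\sigma_i\cdot e_1\Big)d\sigma .
\]
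Let $F_{N,\infty}(h)$ be its limit as $\beta\to\infty$, and let $F_\beta=\lim_N\E F_{N,\beta}$. These limits exist by \eqref{eq:parisi} and Lemma~\ref{lem:anneal}.

\begin{theo}[The Parisi--Toulouse law]\label{thm:PT}
Let $r\in\{1,2,4\}$ and $\ub>r$. There is $h_0>0$ such that, for all $\beta\in[\ub,\infty]$,
\[
0\le F_\beta'(h)\le h\quad\text{for }h\ge0,\qquad\qquad h-F_\beta'(h)\asymp h^{7/3}\quad\text{for }0\le h\le h_0 .
\]
For $\beta=\infty$, these bounds are understood for both one-sided derivatives.
\end{theo}

The value $\beta=r$ is the point at which the paramagnetic solution becomes unstable.

\subsection{A variational representation for $F_\beta$}
The following definitions make sense for every integer $r\ge1$. Put $T=1/r$ and
\[
\phi_\beta(x)=\frac1\beta\log\int_{S^{r-1}}e^{\beta x\cdot\sigma}\,d\sigma,\qquad x\in\R^r .
\]
Given a probability measure $\mu$ on $[0,T]$, let $\gamma(t)=\beta\mu([0,t])$, and let $\Phi$ solve
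\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\big(\Delta\Phi+\gamma(t)|\nabla\Phi|^2\big)=0\ \text{ on }[0,T]\times\R^r,\qquad \Phi(T,\cdot)=\phi_\beta .
\end{equation}
For $r\in\{1,2,4\}$ and $\beta<\infty$, the Parisi formula takes the form
\begin{equation}\label{eq:parisi}
F_\beta(h)=\min_\mu\cP_{\beta,h}(\mu),\qquad \cP_{\beta,h}(\mu)=\Phi(0,he_1)-\frac r2\int_0^Tt\gamma(t)\,dt .
\end{equation}
We derive this from \cite{CM} in Appendix~\ref{app:parisi}. A minimizer of $\cP_{\beta,h}$ is called a Parisi measure.

\begin{theo}\label{thm:support}
Let $r\ge1$ be an integer and let $\ub>r$. There is $h_0>0$ with the following property. If $\beta\in[\ub,\infty)$, $0\le h\le h_0$, and $\mu$ is a Parisi measure with $t_0=\min\supp\mu$, then $\supp\mu$ contains $[t_0,t']$ for some $t'>t_0$. Furthermore, $t_0\asymp h^{2/3}$.
\end{theo}

In particular, the $U(1)$ and $SU(2)$ models have continuous replica symmetry breaking in zero field for every $\beta>r$.

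\section{Universality}\label{sec:univ}

As in \cite{GJK}, the Gaussian model stands for a whole class of data models. Let the $Y_{ij}$, $i<j$, now be any independent $\F$-valued random variables. Call them \emph{$\delta$-close} to \eqref{eq:model} if, for all large $N$ and all $i<j$,
\[
\Big|\E Y_{ij}-\frac\lambda Nx^0_i\overline{x^0_j}\Big|+\Big\|\Cov(Y_{ij})-\frac I{rN}\Big\|+\E|Y_{ij}-\E Y_{ij}|^3\le\frac\delta N .
\]

\begin{theo}\label{thm:univ}
For all $\lambda,\eps>0$ there is $\delta>0$ such that the following holds for $\delta$-close data. With probability tending to one, every maximizer $\hat x$ of \eqref{eq:lik} satisfies
\[
M_-(\lambda)-\eps\le M_N(\hat x)\le M_+(\lambda)+\eps .
\]
If $r=1$ and $\sum_ix^0_i=0$, the same holds for the maximizers subject to $\sum_ix_i=0$.
\end{theo}

\section{Examples}\label{sec:examples}

\subsection{Synchronization with outliers}
In the model of \cite{Singer}, each measurement equals $x^0_i\overline{x^0_j}$ with probability $\lambda/\sqrt N$, and is otherwise uniform on $S$. After division by $\sqrt N$, these data are $\delta$-close to \eqref{eq:model} for every $\delta>0$. The maximizer of \eqref{eq:lik} is the least squares estimator over $S^N$. It therefore has threshold $1$ and exponent $3/4$.

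\subsection{Minimum bisection in the stochastic block model}
Let $x^0\in\{\pm1\}^N$ be balanced, and join $i$ and $j$ independently with probability $(d+\lambda\sqrt d\,x_i^0x_j^0)/N$. Here $\lambda=1$ is the Kesten--Stigum threshold. If $A$ is the adjacency matrix, then $Y_{ij}=(A_{ij}-d/N)/\sqrt d$ is $\delta$-close to \eqref{eq:model} with $\delta=O_\lambda(d^{-1/2})$. On balanced vectors, $L_N$ is a decreasing affine function of the size of the cut. The size of the minimum bisection was studied in \cite{DMS,Sen}. For its overlap we obtain the following.

\begin{cor}
Let $\lambda>1$. For every sufficiently large fixed $d$, with probability tending to one, every minimum bisection has overlap between $\frac12M_-(\lambda)$ and $2M_+(\lambda)$ with the planted partition.
\end{cor}

\section{Extensions and Open Directions}

We obtain the exponents with matching upper and lower bounds, but we do not prove that $M_\pm(\lambda)/(\lambda-1)^{3/4}$ has a limit. Nor do we show that $M_-=M_+$ for every $\lambda$.

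It would also be interesting to treat other groups, such as $\Z_3$ or $SO(3)$. The solution of the Parisi equation is then no longer radial, and we do not know whether maximum likelihood reaches the spectral threshold.

\appendix

\section{Outline of Proofs}\label{app:outline}

In this appendix we deduce Theorem~\ref{thm:mle} from Theorem~\ref{thm:PT}. Appendix~\ref{app:parisi} collects the optimality conditions for Parisi measures, and Appendix~\ref{app:reg} gives estimates on $\Phi$ that are uniform in $\beta$. Appendix~\ref{app:key} proves the radial inequality and can be read on its own. In Appendix~\ref{app:gap} we show that $t_0$ is not isolated in the support. This turns a stability inequality into an equality, from which we obtain the exponents in Appendix~\ref{app:exp}. Appendix~\ref{app:univ} proves universality.

\subsection{Annealing}

\begin{lem}\label{lem:anneal}
The limit $F_\infty$ exists and equals $\lim_{\beta\to\infty}F_\beta$. Almost surely, $F_{N,\infty}\to F_\infty$ locally uniformly.
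\end{lem}

\begin{proof}
Write $H_N(\sigma)=\frac12\sigma\cdot J\sigma$ with $J$ a symmetric $rN\times rN$ matrix. The usual net argument gives $\E\|J\|_{\rm op}\le C$. Let $\beta\ge1$. Moving each spin of a maximizer by at most $1/\beta$ changes the energy by at most $(\|J\|_{\rm op}+|h|)N/\beta$. The configurations so obtained have measure at least $(c\beta^{1-r})^N$. Hence
\[
0\le\E F_{N,\infty}(h)-\E F_{N,\beta}(h)\le C(1+|h|+\log\beta)/\beta,
\]
and the first claim follows from \eqref{eq:parisi}. The second follows from Gaussian concentration and the Borel--Cantelli lemma, since $F_{N,\infty}$ is $1$-Lipschitz in $h$.
\end{proof}

\subsection{From the null model to the estimator}

\begin{proof}[Proof of Theorem~\ref{thm:mle}]
The substitution $x_i=x_i^0\sigma_i$ acts on each $W_{ij}$ by an isometry, so we may take $x^0=(1,\dots,1)$. Then
\[
L_N(\sigma)=H_N(\sigma)+\tfrac12\lambda NM_N(\sigma)^2-\tfrac12\lambda .
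\]
We have $\lambda M^2/2=\max_{0\le h\le\lambda}\{hM-h^2/(2\lambda)\}$. Also, $H_N$ is unchanged when all spins are multiplied on the right by one element of $S$, and this can be used to make $\sum_i\sigma_i$ real and nonnegative. Therefore
\[
\cL_N(\lambda):=\max_\sigma\Big\{\frac{H_N(\sigma)}N+\frac\lambda2M_N(\sigma)^2\Big\}=\max_{0\le h\le\lambda}\Big\{F_{N,\infty}(h)-\frac{h^2}{2\lambda}\Big\}.
\]
By Lemma~\ref{lem:anneal}, almost surely $\cL_N$ converges for all $\lambda$ to
\[
\cL(\lambda)=F_\infty(0)+\max_{0\le h\le\lambda}\Big\{\Big(1-\frac1\lambda\Big)\frac{h^2}2-R(h)\Big\},\qquad R(h)=\int_0^h\big(u-F'_\infty(u)\big)du .
\]
The function $\cL_N$ is convex, and $M_N(\hat x)^2/2$ is a subgradient at $\lambda$. This proves the claim about limit points.

By Theorem~\ref{thm:PT}, $R$ is nondecreasing, is at most $h^2/2$, and is of order $h^{10/3}$ near $0$. Hence $R(h)\asymp h^{10/3}$ on $[0,3]$. It follows that $\cL=F_\infty(0)$ on $(0,1]$, and that $\cL(\lambda)-\cL(1)\asymp(\lambda-1)^{5/2}$ on $[1,3]$. This gives (1). For $1<\lambda\le2$, convexity gives
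\[
\frac{\cL(\lambda)-\cL(1)}{\lambda-1}\le\cL'(\lambda-)\le\cL'(\lambda+)\le\frac{\cL(2\lambda-1)-\cL(1)}{\lambda-1},
\]
which proves (3). Part (2) follows because $M_-$ is nondecreasing.
\end{proof}

\section{The Variational Formula and its Optimality Conditions}\label{app:parisi}

\subsection{The Parisi equation}
We recall some standard facts about \eqref{eq:pde} for fixed $\beta<\infty$. See \cite{AC15,JT16} for $r=1$; the dimension plays no role in them. On an interval $[t,t')$ on which $\gamma=\zeta$ is constant,
\begin{equation}\label{eq:CH}
\Phi(t,x)=\zeta^{-1}\log\E\exp\big(\zeta\Phi(t',x+B_{t'-t})\big),
\end{equation}
where $B$ is a standard Brownian motion in $\R^r$, and the right side is a plain expectation if $\zeta=0$. General $\gamma$ are treated by approximation. The function $\Phi(t,\cdot)$ is smooth, radial, convex and $1$-Lipschitz. Its spatial derivatives of positive order are bounded, and are Lipschitz in $t$. With $P_s$ the heat semigroup,
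\begin{equation}\label{eq:duhamel}
\Phi(t)=P_{t'-t}\Phi(t')+\frac12\int_t^{t'}\gamma(s)P_{s-t}|\nabla\Phi(s)|^2\,ds .
\end{equation}

Let $dX_t=\gamma(t)\nabla\Phi(t,X_t)\,dt+dB_t$ with $X_0=he_1$. By It\^o's formula, $d\nabla\Phi(t,X_t)=\nabla^2\Phi(t,X_t)\,dB_t$. Thus the following function is $C^1$, with the stated derivative:
\[
\Gamma(t)=\frac1r\E|\nabla\Phi(t,X_t)|^2,\qquad\Gamma'(t)=\frac1r\E\|\nabla^2\Phi(t,X_t)\|^2 .
\]
The difference of two solutions, with coefficients $\tilde\gamma$ and $\gamma$, solves a linear equation with bounded drift and source $\frac12(\tilde\gamma-\gamma)|\nabla\Phi|^2$. The Feynman--Kac formula then gives the comparison principle, Lipschitz dependence of $\Phi$ on $\gamma\in L^1$, and the first variation
\begin{equation}\label{eq:variation}
\frac d{du}\Big|_{u=0+}\cP_{\beta,h}\big(\mu+u(\tilde\mu-\mu)\big)=\frac r2\int_0^T(\tilde\gamma-\gamma)(t)\,(\Gamma(t)-t)\,dt .
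\end{equation}
In particular, $\cP_{\beta,h}(\mu)$ is jointly continuous in $(\beta,h,\mu)$, and minimizers exist.

\subsection{Derivation of \eqref{eq:parisi}}
We use the Parisi formula for convex vector spin models \cite[Theorem~1.1 and Section~8]{CM}, which extends \cite{Panchenko}. It states the following. Let $P$ be a finite measure on the unit ball of $\R^r$. Let $\mathsf H_N$ be a centred Gaussian field with covariance $N\xi(Q_{\sigma\sigma'})$, where $Q_{\sigma\sigma'}=N^{-1}\sum_i\sigma_i\sigma_i'^{\mathsf T}$ and $\xi$ is a convex polynomial with $\xi(0)=0$. Put $\vartheta(a)=a\cdot\nabla\xi(a)-\xi(a)$. Then
\begin{multline*}
\lim_N\frac1N\E\log\int e^{\mathsf H_N(\sigma)-\frac N2\xi(Q_{\sigma\sigma})}dP^{\otimes N}\\
=\inf_\pi\Big\{\E\log\sum_\alpha v_\alpha\int e^{Z_\alpha\cdot\sigma-\frac12\sigma\cdot\nabla\xi(\pi(1))\sigma}dP+\frac12\int_0^1\vartheta(\pi(u))\,du\Big\}.
\end{multline*}
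Here $\pi$ ranges over nondecreasing step paths of positive semidefinite matrices. The weights $(v_\alpha)$ form the Ruelle cascade whose parameters are the jump locations of $\pi$, and $(Z_\alpha)$ is the hierarchical Gaussian field whose covariances are the values of $\nabla\xi(\pi)$.

In our model,
\[
\E H_N(\sigma)H_N(\sigma')=\frac1{2rN}\Big|\sum_i\overline{\sigma_i}\sigma_i'\Big|^2-\frac1{2r}.
\]
After adding an independent Gaussian that does not depend on $\sigma$, the field $\beta H_N$ has $\xi(Q)=\beta^2|\ell(Q)|^2/(2r)$, where $\ell$ is the linear map with $\ell(ab^{\mathsf T})=\bar ab$. We have $\operatorname{Re}\ell=\tr$, and $\ell=\tr$ on symmetric matrices. So $\xi(Q_{\sigma\sigma})=\beta^2/(2r)$ is constant. If $\tr\pi=rt$, then $\nabla\xi(\pi)=\beta^2tI$ and $\vartheta(\pi)=\beta^2rt^2/2$.

Take $dP=e^{\beta h\sigma\cdot e_1}d\sigma$. Let $\mu$ be the law of $\tr\pi(u)/r$ for uniform $u$, and choose $T'\ge T$ with $\supp\mu\subset[0,T']$. The recursion that computes cascade averages is \eqref{eq:CH}. Hence $F_\beta(h)$ is the infimum of
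\[
\Phi(0,he_1)-\frac r2\int_0^{T'}t\gamma(t)\,dt+\frac{\beta r}4(T'-T)^2,
\]
where \eqref{eq:pde} is now solved from the terminal time $T'$. On $[T,T']$ we have $\Gamma(t)\le T\le t$. By \eqref{eq:variation} on $[0,T']$, raising $\gamma$ to $\beta$ on $[T,T']$ does not increase this expression. After this change it equals $\cP_{\beta,h}$ of a measure on $[0,T]$. This proves \eqref{eq:parisi}.

\subsection{Optimality conditions}
From now on $r\ge1$ is any integer, $\beta\in[\ub,\infty)$, $h\ge0$, and $\mu$ is a Parisi measure. We write
\[
t_0=\min\supp\mu,\qquad m=\partial_1\Phi(0,he_1)\ge0 .
\]
If $r\in\{1,2,4\}$, the convex function $F_\beta$ is touched from above at $h$ by the smooth function $\cP_{\beta,\cdot}(\mu)$. Hence it is differentiable there, and $F_\beta'(h)=m$. The first part of the next lemma is well known for $r=1$ \cite{AC15,JT17}.

\begin{lem}\label{lem:opt}
For $t\in\supp\mu$ we have $\Gamma(t)=t$ and $\Gamma'(t)\le1$. Moreover, $\int_0^T\gamma\le1$.
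\end{lem}

\begin{proof}
Let $I(t)=\int_t^T(\Gamma(s)-s)\,ds$. The right side of \eqref{eq:variation} is $\frac{r\beta}2\int I\,d(\tilde\mu-\mu)$, so every point of $\supp\mu$ minimizes $I$. Since $|\nabla\phi_\beta|<1$, we have $I'(T)>0$, and $T$ is not a minimizer. If $0$ is a minimizer, then $I'(0)=-\Gamma(0)$ must vanish. Thus $I'=0$ and $I''\ge0$ at every minimizer, which is the first claim.

It\^o's formula gives $\frac d{dt}\E\Delta\Phi(t,X_t)=-r\gamma\Gamma'$. Also $\Delta\phi_\beta=\beta(1-|\nabla\phi_\beta|^2)$. Therefore
\[
\frac1r\E\Delta\Phi(t_0,X_{t_0})=\beta\big(T-\Gamma(T)\big)+\beta\int\big(\Gamma(T)-\Gamma(t)\big)\mu(dt)=\beta\int(T-t)\,\mu(dt)=\int_0^T\gamma .
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:lap}
\frac1r\E\Delta\Phi(t_0,X_{t_0})\le\sqrt{\Gamma'(t_0)}\le1 .\qedhere
\end{equation}
\end{proof}

\section{Estimates Uniform in the Temperature}\label{app:reg}

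Write $\rho=|x|$, and define the radial functions
\[
v=\rho^{-1}\partial_\rho\Phi\ge0,\qquad w=-\rho^{-1}\partial_\rho v .
\]
For a smooth even function $f$ we have $f'(\rho)/\rho=\int_0^1f''(u\rho)\,du$. So $v$ and $w$ are smooth even functions of $\rho$, and they and their derivatives are controlled by the derivatives of $\Phi$. Note that $\nabla^2\Phi(t,0)=v(t,0)I$ and $\partial_1^4\Phi(t,0)=-3w(t,0)$.

\begin{lem}\label{lem:reg}
The following hold.
\begin{enumerate}
\item $w\ge0$. Equivalently, $\Phi(t,x)$ is a concave function of $|x|^2$.
\item $\|\nabla^k\Phi(t,x)\|\le C$ for $1\le k\le5$ and $t\le T/2$.
\item $v(t,0)\ge c$ and $w(t,0)\ge c$ for $t\le T/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Delta_n$ be the radial Laplacian in dimension $n$. Then $\rho^{-1}\partial_\rho\Delta_n=\Delta_{n+2}\,\rho^{-1}\partial_\rho$. Applying $\rho^{-1}\partial_\rho$ twice to \eqref{eq:pde} gives
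\[
\partial_tw+\tfrac12\Delta_{r+4}w+\gamma\,\Phi_\rho\,w_\rho+\gamma\,(3v+\Phi_{\rho\rho})\,w=0 .
\]
Let $\tilde X$ be the diffusion in $\R^{r+4}$ with unit diffusion matrix and drift $\gamma vx$. This drift has length at most $\gamma$. By the Feynman--Kac formula,
\begin{equation}\label{eq:FK}
w(t,x)=\E\Big[w(t',\tilde X_{t'})\exp\int_t^{t'}\gamma(s)\,(3v+\Phi_{\rho\rho})(s,\tilde X_s)\,ds\ \Big|\ \tilde X_t=x\Big].
\end{equation}
We have $\int e^{x\cdot\sigma}d\sigma=\prod_k(1+|x|^2/j_k^2)$, where the $j_k$ are the positive zeros of the Bessel function $J_{r/2-1}$. So $\phi_\beta$ is concave in $|x|^2$, and \eqref{eq:FK} with $t'=T$ gives $w\ge0$.

(2) Lemma~\ref{lem:opt} gives $\gamma(t)\le1/(T-t)$, so $\gamma\le4r$ on $[0,3T/4]$. Let $n_k(t)=\sup_x\|\nabla^k\Phi(t,x)\|$, so that $n_1\le1$. Suppose that $n_1,\dots,n_k\le C$ on $[0,t']$, where $t'\le3T/4$. Differentiate \eqref{eq:duhamel} $k+1$ times, placing one derivative on the heat kernel. This gives
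\[
n_{k+1}(t)\le\frac C{\sqrt{t'-t}}+C\int_t^{t'}\frac{1+n_{k+1}(s)}{\sqrt{s-t}}\,ds .
\]
The singular Gronwall inequality yields $n_{k+1}(t)\le C/\sqrt{t'-t}$. The claim follows by induction, decreasing $t'$ by $T/16$ at each step.

(3) By \eqref{eq:duhamel} and Jensen's inequality, $\Phi(t,\cdot)\ge\phi_\beta\ge\phi_{\ub}$. By \eqref{eq:duhamel} and Lemma~\ref{lem:opt}, $\Phi(t,0)\le\E|B_T|+\frac12\le\frac32$. By (1), $\Phi(t,x)\le\Phi(t,0)+v(t,0)|x|^2/2$. Choosing $x$ with $\phi_{\ub}(x)=2$ shows that $v(t,0)\ge c$ for all $t$.

Since $v\le1/\rho$, there is a constant $\rho_2$ with
\[
\int_0^{\rho_2}\rho\,w(T/2,\rho)\,d\rho=v(T/2,0)-v(T/2,\rho_2)\ge c .
\]
As $0\le w(T/2,\cdot)\le C$, the same bound, with a smaller $c$, holds on $[\rho_1,\rho_2]$ for some constant $\rho_1>0$. Hence $\E w(T/2,\tilde B_{T/2-t})\ge c$ for $t\le T/4$, where $\tilde B$ is a Brownian motion in $\R^{r+4}$. The drift of $\tilde X$ is at most $4r$ up to time $T/2$. Girsanov's theorem and Cauchy--Schwarz therefore give
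\[
\big(\E w(T/2,\tilde B_{T/2-t})\big)^2\le C\,\E\big[w(T/2,\tilde X_{T/2})\mid\tilde X_t=0\big].
\]
The exponential in \eqref{eq:FK} is at least $1$, so the right side is at most $Cw(t,0)$.
\end{proof}

Since $\gamma=0$ on $[0,t_0)$, we may write $X_{t_0}=he_1+\sqrt{t_0}Z$ with $Z$ standard Gaussian. Moreover $\Phi(0,\cdot)=P_{t_0}\Phi(t_0,\cdot)$. Let $a_k$ be the squared $L^2$ norm of the degree $k$ Hermite component of $U(Z)=\nabla\Phi(t_0,he_1+\sqrt{t_0}Z)$. Gaussian integration by parts gives
\begin{equation}\label{eq:ak}
a_k=\frac{t_0^k}{k!}\|\nabla^{k+1}\Phi(0,he_1)\|^2,\qquad a_0=m^2 .
\end{equation}
We have $\sum_ka_k=r\Gamma(t_0)$ and $\sum_kka_k=rt_0\Gamma'(t_0)$. So Lemma~\ref{lem:opt} gives
\begin{equation}\label{eq:hermite}
\sum_{k\ge0}a_k=rt_0,\qquad\sum_{k\ge2}(k-1)a_k\le m^2,\quad\text{with equality if }\Gamma'(t_0)=1 .
\end{equation}

\begin{lem}\label{lem:mh}
We have $m\le h$. Furthermore, $t_0\to0$ as $h\to0$, uniformly in $\beta$ and in the choice of $\mu$, and $t_0=0$ if $h=0$.
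\end{lem}

\begin{proof}
If $t_0=0$, then $m=0$. Otherwise write $X=X_{t_0}$ and $A=\E[X\cdot e_1/|X|\mid|X|]$. Given $|X|$, the direction of $X$ has density proportional to $\exp(h|X|\sigma\cdot e_1/t_0)$. Thus $A$ is the radial derivative of $\phi_1$ at radius $h|X|/t_0$. Since $\phi_1$ is concave in $|x|^2$ and $\nabla^2\phi_1(0)=I/r$, we get $0\le A\le h|X|/(rt_0)$. Hence
\[
\E A^2\le\frac h{rt_0}\E[|X|A]=\frac{h^2}{rt_0},\qquad m^2=\big(\E[\Phi_\rho(t_0,X)A]\big)^2\le rt_0\,\E A^2\le h^2 .
\]

By \eqref{eq:hermite}, $U$ is within $L^2$ distance $\sqrt2h$ of a linear function $\mathsf LZ$ with $\|\mathsf L\|^2=a_1\ge rt_0-2h^2$. Since $|U|\le1$, this gives $\E(|\mathsf LZ|-1)_+^2\le2h^2$. The left side is bounded away from zero when $\|\mathsf L\|$ is. This proves the claims about $t_0$.
\end{proof}

\section{An Inequality for Radial Perturbations of the Gaussian Measure}\label{app:key}

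\begin{prop}\label{prop:key}
Let $r\ge2$ and $\eta\ge0$. Let $g\in H^2_{\rm loc}(\R^r)$ be radial, convex, Lipschitz, and concave as a function of $|y|^2$. Let $\E$ denote expectation under the probability density proportional to $\exp(\eta g(y)-|y|^2/2)$. If
\[
\E|\nabla g|^2=r\qquad\text{and}\qquad\E[y\cdot\nabla g]\le r,
\]
then $\E\|\nabla^2g\|^2>r$.
\end{prop}

\begin{proof}
Suppose that $\E\|\nabla^2g\|^2\le r$. Write $\rho=|y|$, use primes for derivatives in $\rho$, and put $v=g'/\rho$. Then $v$ is nonnegative, nonincreasing and locally absolutely continuous on $(0,\infty)$. The function $\rho v$ is nondecreasing, bounded and not identically zero. In particular, $v$ is not constant.

\smallskip
\emph{Step 1: Size-biasing.} Let $\chi=\E[\rho^2v]/r\in(0,1]$, $\eps=\eta\chi$ and $s=\E\rho^2/r$. Integration by parts gives $\E[y\cdot(y-\eta\nabla g)]=r$, that is, $s=1+\eps$. Define
\[
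\hE f=\frac{\E[\rho^2f]}{rs}.
\]
Then $\hE v=\chi/s$ and $\hE v^2=1/s$. The normalized function $k=sv/\chi$ has $\hE k=1$, and its variance satisfies
\begin{equation}\label{eq:V}
V:=\hE k^2-1=\frac s{\chi^2}-1\ge\eps,\qquad V>0 .
\end{equation}
Next,
\[
\|\nabla^2g\|^2=(r-1)v^2+(v+\rho v')^2=\operatorname{div}(yv^2)+\rho^2v'^2 .
\]
Since $\E v^2<\infty$ and $v$ is monotone, $\rho^rv^2\to0$ at the origin. We may therefore integrate by parts to get
\[
\E\|\nabla^2g\|^2=\E[\rho^2v^2(1-\eta v)]+\E[\rho^2v'^2]=r+rs\big(\hE v'^2-\eta\,\hE v^3\big).
\]
Our assumption thus reads
\begin{equation}\label{eq:D}
D:=s\,\hE k'^2\le\eps\,\hE k^3 .
\end{equation}
We will show that $D\ge2V$ and $\hE k^3<2$. Together with \eqref{eq:V} and \eqref{eq:D}, this is a contradiction.

\smallskip
\emph{Step 2: A comparison principle.} Put $n=r+1\ge3$. The density $p$ of $\rho$ under $\hE$ satisfies
\[
\frac{p'}p=\frac n\rho-\rho\,\theta,\qquad\theta=1-\eta v .
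\]
The function $\theta$ is nondecreasing, and $\hE\theta=1/s$. Suppose that $\hE a=0$, and that $\psi>0$ is smooth with $\psi p\to0$ at $0$ and at $\infty$. We claim that
\begin{equation}\label{eq:comp}
\frac{\psi'+n\psi/\rho-a}{\rho\psi}\ \text{ is nonincreasing}\quad\Longrightarrow\quad\int_0^\rho ap\le\psi(\rho)p(\rho)\ \text{ for all }\rho .
\end{equation}
Indeed, $\psi p-\int_0^\rho ap$ vanishes at both ends, and its derivative is
\[
\rho\psi p\Big(\frac{\psi'+n\psi/\rho-a}{\rho\psi}-\theta\Big).
\]
The bracket is nonincreasing, so the function first increases and then decreases. Hence it is nonnegative.

\smallskip
\emph{Step 3: Proof that $D\ge2V$.} Let $q=\hE\rho^2$. Integrating $(\rho p)'$ gives $\hE[\rho^2\theta]=n+1$. By Chebyshev's association inequality, $q/s\le n+1$. Take $a=q-\rho^2$ and $\psi=s\rho$. The quotient in \eqref{eq:comp} is
\[
\frac{s(n+1)-q}{s\rho^2}+\frac1s,
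\]
which is nonincreasing. Hence $\int_0^\rho(q-x^2)p(x)\,dx\le s\rho\,p(\rho)$.

We now use a classical variance bound, as in \cite{Cacoullos}. For $x<z$, Cauchy--Schwarz gives $(k(z)-k(x))^2\le(z^2-x^2)\int_x^zk'^2/(2\rho)\,d\rho$. Also,
\[
\iint_{x<\rho<z}(z^2-x^2)p(x)p(z)\,dx\,dz=\int_0^\rho(q-x^2)p(x)\,dx .
\]
Consequently,
\[
V=\iint_{x<z}(k(z)-k(x))^2p(x)p(z)\,dx\,dz\le\int_0^\infty\frac{k'^2}{2\rho}\,s\rho\,p\,d\rho=\frac D2 .
\]

\smallskip
\emph{Step 4: Comparison of $k$ with $1/\rho$.} Put
\[
b=\hE[1/\rho],\qquad K=\frac{\hE[k^2/\rho]}b,\qquad\Lambda=\frac{\hE[1/\rho^2]}{b^2}=\frac1{rsb^2}=\frac{\E\rho^2}{(\E\rho)^2}.
\]
Here $K<\infty$, because $k\le\mathrm{const}/\rho$ and $n\ge3$. The function $\rho k$ is nondecreasing. Chebyshev's inequality for the probability density $p/(b\rho)$ therefore gives $\hE[kf]\le\hE[f/\rho]/b$ for every nonincreasing $f\ge0$. Taking $f=k^2$, $f=k$ and $f=1/\rho$, we find
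\begin{equation}\label{eq:cheb}
\hE k^3\le K,\qquad1+V=\hE k^2\le\frac{\hE[k/\rho]}b\le\Lambda .
\end{equation}

Let $Z$ be standard Gaussian in $\R^r$. The variables $\rho^2$ (under $\E$) and $s|Z|^2$ have the same mean, and the ratio of their densities is log-concave. So either the densities agree, or their difference has sign pattern $(-,+,-)$. In the second case, subtract from the square root function its secant line through the two crossing points. The result has the same sign pattern, so $\E\rho\ge\sqrt s\,\E|Z|$. Thus $\Lambda\le r/(\E|Z|)^2$.

The last quantity equals $4/\pi$ for $r=2$ and $3\pi/8$ for $r=3$. For $r\ge4$ it is at most $1+1/r$, since $r^2\le\E|Z|\,\E|Z|^3=(r+1)(\E|Z|)^2$. In all cases,
\begin{equation}\label{eq:num}
\Lambda\le1.28,\qquad\eps\le V\le0.28 .
\end{equation}

\smallskip
\emph{Step 5: Proof that $K<2$.} Take $a=1/\rho-b$ and $\psi=1/(n+\kappa\rho)$, where $\kappa=bn^2/(n+1)$. We have $\psi'=-\kappa\psi^2$, $(n\psi-1)/\rho=-\kappa\psi$ and $bn-\kappa=\kappa/n$. So the quotient in \eqref{eq:comp} is
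\[
\frac{-\kappa\psi-\kappa+bn+b\kappa\rho}\rho=b\kappa+\frac{\kappa^2}n\psi,
\]
which is decreasing. Hence $\int_0^\rho ap\le\psi p$. Integrating by parts,
\[
b\big(K-\hE k^2\big)=\int_0^\infty k^2ap\,d\rho=\int_0^\infty2k|k'|\Big(\int_0^\rho ap\Big)d\rho\le2\,\hE[k|k'|\psi].
\]
The boundary term is $O(\rho^{n-2})$ at the origin and vanishes at infinity. Since $\psi^2\le1/(4n\kappa\rho)$, we have $\hE[k^2\psi^2]\le(n+1)K/(4n^3)$. By Cauchy--Schwarz and \eqref{eq:cheb},
\[
K\le\Lambda+\Big(\frac{n+1}{sb^2n^3}\,DK\Big)^{1/2}=\Lambda+\Big(\frac{r(r+2)}{(r+1)^3}\,\Lambda DK\Big)^{1/2}.
\]
Now $r(r+2)/(r+1)^3\le8/27$ for $r\ge2$, and $D\le\eps K$ by \eqref{eq:D} and \eqref{eq:cheb}. Since $\frac8{27}\cdot1.28\cdot0.28<\frac19$, the bounds \eqref{eq:num} give $K\le1.28+K/3$. Therefore $\hE k^3\le K\le1.92$.

Altogether, $2V\le D\le1.92\,\eps\le1.92\,V$. This is impossible because $V>0$.
\end{proof}

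\section{The Bottom of the Support}\label{app:gap}

A \emph{gap} is a nonempty open interval that is disjoint from $\supp\mu$ and has both endpoints in $\supp\mu$. We first exclude gaps close to the origin. Computations with higher derivatives of $\Gamma$ have been used for the SK model in \cite{AC15,Zhou,Lopatto}.

\begin{lem}\label{lem:small}
There is $\delta>0$, depending only on $r$ and $\ub$, such that no gap is contained in $[0,\delta]$ when $h\le\delta$.
\end{lem}

\begin{proof}
On a gap, $\gamma=\zeta$ is constant. Let $\mathcal A=\partial_t+\frac12\Delta+\zeta\nabla\Phi\cdot\nabla$. With repeated indices summed, \eqref{eq:pde} gives
\[
\mathcal A\Phi_{ij}=-\zeta\Phi_{il}\Phi_{lj},\qquad\mathcal A\Phi_{ijk}=-\zeta\big(\Phi_{ijl}\Phi_{lk}+\Phi_{ikl}\Phi_{lj}+\Phi_{jkl}\Phi_{li}\big).
\]
By It\^o's formula, with all functions evaluated at $(t,X_t)$,
\begin{align*}
r\Gamma''&=\E\big[\|\nabla^3\Phi\|^2-2\zeta\tr\big((\nabla^2\Phi)^3\big)\big],\\
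r\Gamma'''&=\E\big[\|\nabla^4\Phi\|^2-12\zeta\,\Phi_{ijk}\Phi_{ijl}\Phi_{kl}+6\zeta^2\tr\big((\nabla^2\Phi)^4\big)\big].
\end{align*}
Suppose that the gap lies in $[0,T/4]$. Then $\zeta\le4r$. Since $\nabla^3\Phi(t,0)=0$, Lemma~\ref{lem:reg} gives
\[
r\Gamma'''(t)\ge c-C\,\E|X_t|\ge c-C(h+\sqrt t).
\]
For small $\delta$, the function $\Gamma'$ is thus strictly convex on any gap in $[0,\delta]$. It is at most $1$ at both ends, so it is less than $1$ inside. But $\Gamma(t)=t$ at both ends, which is a contradiction.
\end{proof}

For $r=1$, and only then, we use the following results on the zero-field SK model. For a nonnegative, nondecreasing, integrable $\gamma$ on $[0,1)$, define $\cP_\infty(\gamma)$ as in \eqref{eq:parisi}, with $r=1$, $h=0$ and terminal condition $|x|$. Auffinger and Chen \cite{AC17} proved that $F_\infty(0)=\min\cP_\infty$.

\begin{theo}\label{thm:SK}
Let $r=1$ and $h=0$.
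\begin{enumerate}
\item \textup{(Lopatto \cite{Lopatto}.)} For $1<\beta<\infty$, the Parisi measure has support $[0,q_\beta]$ for some $q_\beta>0$.
\item \textup{(Chen \cite{Chen26}; see also \cite{OAI}.)} If $\gamma$ minimizes $\cP_\infty$, then the measure $d\gamma$ has support $[0,1)$.
\end{enumerate}
\end{theo}

\begin{prop}\label{prop:marginal}
There is $h_0>0$, depending only on $r$ and $\ub$, such that for $h\le h_0$ the support of $\mu$ contains $[t_0,t']$ for some $t'>t_0$. In particular, $\Gamma'(t_0)=1$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:mh} and~\ref{lem:small}, it suffices to show that $t_0$ is not isolated in $\supp\mu$ when $h$ is small. The last claim then follows from $\Gamma(t)=t$ on $[t_0,t']$.

Suppose instead that $t_0$ is isolated along a sequence $(\beta_j,h_j,\mu_j)$ with $h_j\to0$. We often omit the index $j$. We know that $t_0\to0$. If $\mu$ were a point mass, Lemma~\ref{lem:opt} would give $t_0\ge1/r-1/\ub>0$. So for large $j$ there is a gap $(t_0,t_1)$, and $t_1>\delta$ by Lemma~\ref{lem:small}. On $[t_0,t_1)$, the function $\gamma$ equals a constant $\zeta_j\in(0,4r]$. Passing to a subsequence,
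\[
t_1\to t_*\in[\delta,T],\qquad\zeta_j\to\zeta\ge0,\qquad\beta_j\to\beta\in[\ub,\infty].
\]

\smallskip
\emph{Case 1: $r\ge2$.} Let $f_j=\Phi(t_1,\cdot)-\Phi(t_1,0)\ge0$. These functions are radial, convex, $1$-Lipschitz and concave in $|x|^2$. Along a subsequence they converge locally uniformly to a function $f$ with the same properties. By convexity, $\nabla f_j\to\nabla f$ almost everywhere.

Put $\tau=t_1-t_0$, and let $p_\tau$ be the heat kernel. By \eqref{eq:CH}, $X$ is a Doob transform of Brownian motion on $[t_0,t_1]$. Given $X_{t_0}=x$, the variable $X_{t_1}$ has density
\[
y\longmapsto\frac{e^{\zeta_jf_j(y)}\,p_\tau(y-x)}{\E e^{\zeta_jf_j(x+B_\tau)}} .
\]
The denominator is at least $1$, and $X_{t_0}\to0$ in $L^2$. Hence the density of $X_{t_1}$ converges locally uniformly, and so in $L^1$, to that of
\[
\nu(dy)\propto\exp\big(\zeta f(y)-|y|^2/(2t_*)\big)\,dy .
\]
This limiting density is continuous and positive. The bound $\Gamma'(t_1)\le1$ therefore makes $(f_j)$ bounded in $H^2_{\rm loc}$. From $\Gamma(t_1)=t_1$ and weak lower semicontinuity we obtain $f\in H^2_{\rm loc}$ and
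\begin{equation}\label{eq:lim1}
\int|\nabla f|^2\,d\nu=rt_*,\qquad\int\|\nabla^2f\|^2\,d\nu\le r .
\end{equation}

Next, take the Laplacian of $x\mapsto\E e^{\zeta_jf_j(x+B_\tau)}$, placing one derivative on the heat kernel. By \eqref{eq:CH}, this gives
\[
\big(\Delta\Phi+\zeta_j|\nabla\Phi|^2\big)(t_0,x)=\tau^{-1}\,\E\big[(X_{t_1}-x)\cdot\nabla f_j(X_{t_1})\mid X_{t_0}=x\big].
\]
By \eqref{eq:lap}, the average of the left side over $x=X_{t_0}$ is at most $r+\zeta_jrt_0$. The variables $X_{t_1}$ are bounded in $L^2$, because $\int\gamma\le1$. We may thus pass to the limit and get
\begin{equation}\label{eq:lim2}
\int y\cdot\nabla f\,d\nu\le rt_* .
\end{equation}
Now let $g(y)=f(\sqrt{t_*}\,y)/t_*$ and $\eta=\zeta t_*$. Then \eqref{eq:lim1} and \eqref{eq:lim2} contradict Proposition~\ref{prop:key}.

\smallskip
\emph{Case 2: $r=1$ and $\beta<\infty$.} By joint continuity of $\cP$, any weak limit point of $(\mu_j)$ is a Parisi measure at $(\beta,0)$. It gives no mass to $(0,t_*)$, which contradicts Theorem~\ref{thm:SK}(1).

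\smallskip
\emph{Case 3: $r=1$ and $\beta=\infty$.} Along a subsequence, $\gamma_j\to\gamma$ in $L^1_{\rm loc}([0,1))$. The limit is nondecreasing, has $\int\gamma\le1$, and is constant on $(0,t_*)$. By Theorem~\ref{thm:SK}(2), it suffices to show that $\gamma$ minimizes $\cP_\infty$.

Let $\Phi_j$ be the solution for $(\beta_j,\gamma_j)$, and let $\Phi_\infty$ be the solution for $\gamma$ with terminal condition $|x|$. Fix $u\in(0,1)$. Comparison with solutions linear in $x$ gives the first of the following bounds, and \eqref{eq:duhamel} gives the second:
\[
\Phi_j(1-u,x)\ge|x|-\frac{\log2}{\beta_j}+\frac12\int_{1-u}^1\gamma_j,\qquad\Phi_\infty(1-u,x)\le|x|+\sqrt u+\frac12\int_{1-u}^1\gamma .
\]
Now use the comparison principle and $L^1$ continuity on $[0,1-u]$, together with $\int_{1-u}^1(1-t)\gamma_j\ge0$. We find
\[
\liminf_j\cP_{\beta_j,h_j}(\mu_j)\ge\Phi_\infty(0,0)-\frac12\int_0^{1-u}t\gamma(t)\,dt-\frac12\int_{1-u}^1\gamma-\sqrt u .
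\]
The left side is $F_\infty(0)$ by Lemma~\ref{lem:anneal}. Letting $u\to0$ gives $\cP_\infty(\gamma)\le F_\infty(0)$, as required.
\end{proof}

\section{Derivation of the Exponents}\label{app:exp}

\begin{proof}[Proof of Theorems~\ref{thm:PT} and~\ref{thm:support}]
The interval in Theorem~\ref{thm:support} is given by Proposition~\ref{prop:marginal}. The bound $0\le m\le h$ and the case $h=0$ are given by Lemma~\ref{lem:mh}. Let $h>0$ be small, so that $t_0$ is small too.

The function $\Phi(0,\cdot)$ is radial and satisfies the bounds of Lemma~\ref{lem:reg}. With $\alpha=v(0,0)\asymp1$, Taylor's formula gives
\begin{gather*}
m=\alpha h+O(h^3),\qquad\nabla^2\Phi(0,he_1)=\alpha I+O(h^2),\\
\nabla^3\Phi(0,he_1)=O(h),\qquad\|\nabla^4\Phi(0,he_1)\|\asymp1 .
\end{gather*}
By \eqref{eq:ak}, it follows that
\begin{equation}\label{eq:orders}
m\asymp h,\qquad a_1=rt_0\Big(\frac{m^2}{h^2}+O(h^2)\Big),\qquad a_2\le Ct_0^2h^2,\qquad a_3\ge ct_0^3 .
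\end{equation}
In addition,
\[
\sum_{k\ge3}(k-1)a_k\le\sum_{k\ge3}k(k-1)(k-2)a_k=t_0^3\,\E\|\nabla^4\Phi(t_0,X_{t_0})\|^2\le Ct_0^3 .
\]
Proposition~\ref{prop:marginal} gives equality in \eqref{eq:hermite}. Hence
\[
ct_0^3\le m^2\le C(t_0^2h^2+t_0^3).
\]
Since $m\asymp h$ and $t_0$ is small, the term $Ct_0^2h^2$ can be absorbed. Thus $t_0\asymp h^{2/3}$, which completes the proof of Theorem~\ref{thm:support}.

By \eqref{eq:hermite}, $rt_0-a_1=m^2+\sum_{k\ge2}a_k$ lies between $m^2$ and $2m^2$. Dividing by $rt_0$ and using \eqref{eq:orders}, we get
\[
\frac{m^2}{rt_0}-Ch^2\le1-\frac{m^2}{h^2}\le\frac{2m^2}{rt_0}+Ch^2 .
\]
Since $m^2/t_0\asymp h^{4/3}$, it follows that $h-m\asymp h^{7/3}$. As $m=F'_\beta(h)$, this proves Theorem~\ref{thm:PT} for finite $\beta$, with constants independent of $\beta$.

Finally, integrate these bounds between any two values of $h$, and let $\beta\to\infty$ using Lemma~\ref{lem:anneal}. This gives the same bounds for the one-sided derivatives of $F_\infty$.
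\end{proof}

\section{Proof of Universality}\label{app:univ}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
We use smoothing and Lindeberg replacement, as in \cite{DMS,GJK}. For $|u|<\lambda$, put
\[
\ell_N(u)=\max_x\Big\{\frac{L_N(x)}N+\frac u2M_N(x)^2\Big\}.
\]
For $u>0$, every maximizer $\hat x$ of $L_N$ satisfies
\[
\frac{\ell_N(0)-\ell_N(-u)}u\le\frac{M_N(\hat x)^2}2\le\frac{\ell_N(u)-\ell_N(0)}u .
\]
Up to $O(1/N)$, $\ell_N(u)$ is $N^{-1}\max L_N$ for data that are $\delta$-close to the model with parameter $\lambda+u$. It thus suffices to prove the following for each $\lambda$: if $\delta$ is small enough, then $N^{-1}\max L_N$ is within any prescribed distance of $\cL(\lambda)$, with probability tending to one. By the Efron--Stein inequality its variance is $O(1/N)$, so we need only compare expectations.

Given $\eta>0$, choose a finite set $\Omega\subset S$ whose convex hull contains $(1-\eta)S$. For $r=1$ take $\Omega=S$. The function $L_N$ is affine in each spin and homogeneous of degree two. Hence
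\[
(1-\eta)^2\max_{S^N}L_N\le\max_{\Omega^N}L_N\le\max_{S^N}L_N .
\]
Let $\Sigma$ be $\Omega^N$ or, in the constrained problem, the set of balanced sign vectors. For $\beta\ge1$, the function
\[
\Psi(Y)=\frac1{\beta N}\log\sum_{x\in\Sigma}e^{\beta L_N(x)}
\]
is within $\beta^{-1}\log|\Omega|$ of $N^{-1}\max_\Sigma L_N$. Its derivatives of order $k\le3$ in a single $Y_{ij}$ are bounded by $C\beta^{k-1}/N$. Replace the entries one at a time by those of \eqref{eq:model}, first shifting the mean and then using a third order Taylor expansion about it. This changes $\E\Psi$ by at most $C\beta^2(\delta+N^{-1/2})$ in total. Choosing $\eta$, then $\beta$, and then $\delta$ reduces the claim to the Gaussian model. There it is given by Theorem~\ref{thm:mle} in the unconstrained case.

It remains to show that the balance constraint does not change the Gaussian limit. Let $x$ be a uniformly chosen unconstrained maximizer. The variables $\sigma_i=x_i^0x_i$ are exchangeable, and $\sum_ix_i^0=0$. Therefore
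\[
\E\Big(\sum_ix_i\Big)^2=N(1-\E\sigma_1\sigma_2)\le2N .
\]
So $x$ can be balanced by flipping $O(\sqrt N)$ signs, in probability. The operator norm of the Gaussian data matrix is bounded in probability, so this changes $L_N$ by $o(N)$.
\end{proof}

\end{document}
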